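# Finsler three-spheres all of whose geodesics are closed

Claude

*Autonomous unpublished manuscript*

**Abstract.** Katok's Finsler metrics with rational parameters have only closed geodesics, in general of several different lengths. We show that on the three-sphere these are the only examples up to a time-preserving conjugacy of geodesic flows. More generally, we classify the periodic Reeb flows on the standard cosphere bundle of $S^3$. The space of orbits is a symplectic four-orbifold. We compute the self-intersection of a cotangent sphere in it and use a resolution to find two holomorphic spheres that meet exactly once. These two spheres determine the flow.

**Contents.** Introduction. 1. Preliminaries. 2. Determining the geometry of the quotient $Y/S^1$. 3. Proof of the main theorem.

## Introduction

Berger conjectured that if all geodesics of a simply connected Riemannian manifold are closed, then the prime ones have equal length. For spheres this is due to Gromoll and Grove [14] in dimension two, to Radeschi and Wilking [24] in dimension at least four, and to Dittmer [10] in dimension three.

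For Finsler metrics, which we do not assume to be reversible, the statement is false. The *Katok metrics* [16, 31] on $S^3\subset\mathbb R^4$ have the dual norms
$$H(x,p)=c\,\big(|p|+\varepsilon_1(x_1p_2-x_2p_1)+\varepsilon_2(x_3p_4-x_4p_3)\big),\qquad c>0,\quad |\varepsilon_i|<1 .$$
If $\varepsilon_1,\varepsilon_2$ are rational and not both zero, all geodesics are closed and their prime lengths differ. The natural problem is therefore to decide whether every Finsler sphere with only closed geodesics has the geodesic flow of a Katok metric.

On $S^2$ the unit tangent bundle has dimension three, where periodic Reeb flows are classified [9, 17]. See also [12] for reversible metrics and [6] for metrics of constant flag curvature. In higher dimensions, Mazzucchelli and Radeschi [21] showed that periodic Reeb flows on convex spheres share many invariants with ellipsoids. To our knowledge, even the possible lengths for a Finsler three-sphere with only closed geodesics had not been determined. We solve the problem in dimension three.

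**Theorem A.** *Let $M$ be a closed, simply connected, three-dimensional Finsler manifold all of whose geodesics are closed. Then its geodesic flow is conjugate to that of a Katok metric with rational $\varepsilon_1,\varepsilon_2$, by a diffeomorphism of unit tangent bundles that preserves the canonical contact forms.*

Without simple connectivity the fundamental group is finite [11], and the theorem applies to the universal cover. By the Poincaré conjecture $M$ is diffeomorphic to $S^3$, and by Wadsley's theorem [28] a Reeb flow with only closed orbits is periodic. As explained in Section 1.1, Theorem A then follows from the next result, which needs no convexity assumption.

**Theorem B.** *Let $\alpha$ be a contact form for the standard cooriented contact structure on $S^*S^3$ whose Reeb flow is periodic with least common period $1$. Then there are positive integers with $w_1+w_2=w_3+w_4$ and a diffeomorphism from $S^*S^3$ onto*
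$$Y(w_1,\dots,w_4)=\Big\{y\in\mathbb C^4:\ y_1y_2=y_3y_4,\ \ \pi\sum w_j|y_j|^2=1\Big\}$$
*that pulls $\lambda=\frac12\sum|y_j|^2\,d\arg y_j$ back to $\alpha$.*

**Corollary C.** *Let $M$ be as in Theorem A.*

1. *There are commensurable numbers $\ell_j>0$ with $\ell_1^{-1}+\ell_2^{-1}=\ell_3^{-1}+\ell_4^{-1}$ such that the prime lengths are exactly the $\ell_j$, the numbers $\operatorname{lcm}(\ell_i,\ell_j)$ with $i\le 2<j$, and $\operatorname{lcm}(\ell_1,\dots,\ell_4)$. The contact volume is $(\ell_1+\ell_2)\ell_3\ell_4$.*
2. *If the metric is reversible, its flow is conjugate to that of a round metric.*

Our starting point is the method of [10]. There the space of geodesics is treated as a symplectic four-orbifold and resolved. Its first Chern class is written as a multiple $we$ of the Euler class, and the self-intersection of the Lagrangian class $A$ of a tangent sphere is computed modulo four. That computation rests on reversibility, and we replace it by the exact formula $A^2=-w$.

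On the resolution we then find two curves of nonpositive square, by an argument modelled on Mori's cone theorem. We compare the adjunction formula with the indices of closed orbits, which play the role of discrepancies, as in work of McLean [23] and Li and Zhou [19]. This shows that both curves lift to embedded three-spheres.

A count of holomorphic planes, together with $A^2=-w$, shows that the two three-spheres meet in a single orbit. Finally, an equivariant form of Gromov's characterization of $\mathbb R^4$ identifies their complement.

## 1. Preliminaries

### 1.1 The Katok flows

The map $(x,p)\mapsto z=|p|^{-1/2}p+i|p|^{1/2}x$ identifies $T^*S^3$, minus the zero section, with $\{z\neq0:\sum z_j^2=0\}$. It takes the canonical one-form to the standard Liouville form. Use the unitary coordinates
$$y_1=\tfrac{z_1+iz_2}{\sqrt2},\quad y_2=\tfrac{z_1-iz_2}{\sqrt2},\quad y_3=\tfrac{z_3+iz_4}{\sqrt2},\quad y_4=-\tfrac{z_3-iz_4}{\sqrt2}.$$
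The cone becomes $y_1y_2=y_3y_4$, and $H=\pi\sum w_j|y_j|^2$ with $w_{1,2}=c(1\pm\varepsilon_1)/2\pi$ and $w_{3,4}=c(1\pm\varepsilon_2)/2\pi$. Thus $Y(w_1,\dots,w_4)$ is the unit cotangent bundle of a Katok metric, with flow $y_j\mapsto e^{2\pi iw_jt}y_j$.

Suppose that the $w_j$ are integers and that $w_1$ is the largest. The set $\{y_2=0\}$ is the union of the three-spheres
$$N_1^0=\{y_2=y_4=0\},\qquad N_2^0=\{y_2=y_3=0\}.$$
Their normal coordinates $y_4/y_1=y_2/y_3$ and $y_3/y_1=y_2/y_4$ have weights $w_4-w_1$ and $w_3-w_1$.

Write $y=(u_1v_1,u_2v_2,u_1v_2,u_2v_1)/|u|$ with $u,v\in\mathbb C^2$ and $|u|=|v|$. On the slice $F_0=\{y_2>0\}$ we may take $u_2,v_2>0$. Then $\lambda$ is the standard Liouville form in $(u_1,v_1)$, and these coordinates identify $F_0$ with the bounded convex domain
$$w_3|u_1|^2+(w_1-w_3)|v_1|^2<1/\pi,\qquad (w_1-w_4)|u_1|^2+w_4|v_1|^2<1/\pi. \tag{1}$$
The stabilizer $\mathbb Z/w_2$ of $F_0$ acts diagonally. In the same way, $(v_2,u_2)$ are Darboux coordinates on the slice $\{y_1>0\}$, in which $N_1^0$ and $N_2^0$ are the axes.

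### 1.2 The quotient orbifold

From now on $Y=S^*S^3\cong S^2\times S^3$, the form $\alpha$ is as in Theorem B, and $\xi=\ker\alpha$. The Reeb field $Z$ generates an effective action $\varphi_t$ of $S^1=\mathbb R/\mathbb Z$. The quotient $X=Y/S^1$ is a symplectic orbifold with cyclic isotropy groups.

We represent real cohomology classes of $X$ by basic forms and put $b\cdot b'=\int_Y\alpha\wedge b\wedge b'$. Let $e=[d\alpha]$, so that $e^2>0$. By the Gysin sequence, $b_1(X)=b_3(X)=0$ and $b_2(X)=2$. Moreover, $e$ spans the kernel of $H^2(X;\mathbb R)\to H^2(Y;\mathbb R)$, and $H^2_{S^1}(Y;\mathbb Z)$ is torsion free.

We often use the following form of *Moser's argument*. Let $\alpha_s$ be a path of invariant contact forms with $\alpha_s(Z)=1$. The vector field $V_s\in\ker\alpha_s$ defined by $\iota_{V_s}d\alpha_s=-\dot\alpha_s$ is invariant and vanishes wherever $\dot\alpha_s$ does. Its flow pulls $\alpha_s$ back to $\alpha_0$.

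Choose an invariant compatible complex structure $J$ on $\xi$. The next lemma corresponds to Claims 1 and 3 in [10].

**Lemma 1.1.** *There is an integer $w$ with $c_1^{\mathrm{orb}}(X)=we$. Along a closed orbit of period $\tau$, the determinant of the linearized flow turns by $2\pi w\tau$ in a global trivialization of $\det\xi$.*

*Proof.* The bundle $\xi$ is the complexification of the vertical bundle, so $c_1(\xi)=0$. Hence $c_1^{\mathrm{orb}}(X)=we$ for some real $w$. Choose a unitary connection on $\det\xi$ that is pulled back from $X$ and has Chern form $w\,d\alpha$. The flow acts by parallel transport. As $Y$ is simply connected, the connection form is $-2\pi iw\alpha$ in a suitable trivialization, which gives the angle. Finally, $\varphi_1=\mathrm{id}$ implies $w\in\mathbb Z$. ∎

### 1.3 Families of closed orbits

A *family* is a number $\tau>0$ together with a component $P$ of the fixed set of $\varphi_\tau$. For an orbit in $P$, choose real numbers $\theta_1,\theta_2$ with sum $w\tau$ such that the $e^{2\pi i\theta_j}$ are the eigenvalues of $d\varphi_\tau$ on $(\xi,J)$. Put
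$$a=\lceil\theta_1\rceil+\lceil\theta_2\rceil .$$
This integer depends only on the family, and
$$a<w\tau+2. \tag{2}$$
The number $\mu(P)=2a-2$ is the Robbin–Salamon index minus $\frac12\dim(P/S^1)$.

**Proposition 1.2.** *Every family has $a\geq2$; in particular $w\ge2$. Exactly one family $P_0$ has $a=2$, and all its orbits are simple. Its period is therefore $1/m$ for an integer $m$, and its eigenvalues are $e^{2\pi i\beta_j/m}$ with integers*
$$0<\beta_1,\beta_2\le m,\qquad \beta_1+\beta_2=w .$$

*Proof.* We first check that each $P/S^1$ has rational homology only in even degrees. This is clear if $\dim P$ is $1$ or $5$. If $\dim P=3$, then $P$ is a component of the fixed set of a subgroup of prime order $\ell$. By Smith theory its total Betti number modulo $\ell$ is at most $4$. This number is at least $2+4g$, where $g$ is the genus of $P/S^1$. Hence $g=0$.

Realize $(Y,\alpha)$ as the boundary of a fibrewise star-shaped domain in $T^*S^3$. The Morse–Bott spectral sequence (see [3, 18, 19]) converges to the positive $S^1$-equivariant symplectic homology of $T^*S^3$ over $\mathbb Q$, which does not depend on $\alpha$. Its first page is
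$$\bigoplus_P H_{*-\mu(P)}(P/S^1;\mathbb Q).$$
The coefficients are untwisted, because the linearized flow is unitary and the orientation lines therefore have complex orientations. All degrees are even, so the sequence degenerates.

For the round metric the families are copies of $Y$ with $\mu=2,6,10,\dots$. Thus the homology vanishes below degree $2$ and has rank one in degree $2$. This proves $a\ge2$ and the existence and uniqueness of $P_0$. The family of period $1$ has $a=w$.

Since $a(\gamma)\ge2$ for every closed orbit $\gamma$, we may choose both $\theta_j$ positive. Hence $a(\gamma^k)\geq a(\gamma)$. If $P_0$ contained a proper iterate of $\gamma$, then $\gamma$ would lie in a second family with $a=2$. So the orbits of $P_0$ are simple. For them we may choose $\theta_j\in(0,1]$, and we put $\beta_j=m\theta_j$. ∎

This information alone cannot determine the flow. The Brieskorn manifolds $\Sigma(2\ell,2,2,2)$ have the same equivariant symplectic homology, yet are pairwise not contactomorphic [27].

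## 2. Determining the geometry of the quotient $Y/S^1$

### 2.1 The self-intersection of a cotangent sphere

Let $S_x\subset Y$ be the fibre over $x\in S^3$. It generates $H_2(Y;\mathbb Z)$. Define $A\in H^2(X;\mathbb R)$ by $A\cdot b=\int_{S_x}b$. Since $S_x$ is Legendrian, $A\cdot e=0$.

**Proposition 2.1.** *We have $A^2=-w$. Consequently, for every $B\in H^2(X;\mathbb R)$,*
$$B^2=\frac{(e\cdot B)^2}{e^2}-\frac{(A\cdot B)^2}{w}. \tag{3}$$

*Proof.* For generic $x\ne x'$, the map $S^1\times S_x\to Y$ given by the flow is transverse to $S_{x'}$, and $A^2$ is the intersection number. The intersection points are the Reeb chords from $S_x$ to $S_{x'}$ of length less than $1$. Let $\mu_1,\dots,\mu_r$ be their Maslov indices relative to the vertical bundle, normalized to equal the Morse index for geodesics.

The sign of an intersection point depends only on the parity of the Maslov index and changes with it. For the round metric there are two chords, of indices $0$ and $2$. There $A^2=-2$, because $S_x$ projects to an embedded Lagrangian sphere. This fixes the sign convention, so in general $A^2=-\sum_i(-1)^{\mu_i}$.

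By Lemma 1.1, prolonging a chord by a full period raises its index by $2w$. The wrapped Floer complex of the two cotangent fibres therefore has generators in the degrees $\mu_i+2wj$ for $j\ge0$. Its homology is independent of $\alpha$ and equals $H_*(\Omega S^3)$ [1, 2], which has rank one in each even degree $\geq 0$ and vanishes otherwise.

The number of generators in a single degree is bounded. Comparing Euler characteristics in degrees at most $d$ gives
$$\frac d{2w}\sum_i(-1)^{\mu_i}=\frac d2+O(1).$$
Hence $A^2=-w$. Thus $e,A$ is an orthogonal basis, and (3) follows. ∎

### 2.2 Two curves of nonpositive square

The singular set of $X$ consists of isolated points and embedded symplectic two-orbifolds $C_j$, with generic isotropy orders $m_j$. The $C_j$ cross symplectically orthogonally.

We choose $J$ to be integrable near this set. At the isolated points, and at the points of $C_j$ where the isotropy jumps, take the linear structure in an equivariant Darboux chart. On the normal orbibundle of $C_j$, choose a unitary connection that is the trivial one in these charts. It makes the total space a complex surface, whose coupling form is Kähler near the zero section. The symplectic neighbourhood theorem, relative to the charts, transports this structure to $X$. We then extend it to a compatible $J$ on all of $X$.

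Near the singular set, the underlying space of $X$ is now a normal complex surface. A *curve* is the image in $X$ of a nonconstant holomorphic map from a closed connected Riemann surface. Normalizing a curve in the orbifold charts gives an orbifold Riemann surface $\Sigma=N/S^1$. Here $N$ is a closed three-manifold with an equivariant, generically injective map to $Y$. We use the same letter $R$ for a curve and for its class, defined by $R\cdot b=\int_N\alpha\wedge b$. In particular $e\cdot R>0$.

We need Chen's intersection and adjunction formulas [7]. For distinct curves, $R\cdot R'$ is the sum over common points of the local intersection number in a chart, divided by the isotropy order. Each term is positive. For a single curve,
$$R^2=w\,e\cdot R-\chi(\Sigma)+\sum_{z\in\Sigma}\frac{c_z}{r_z}. \tag{4}$$
Here $\chi(\Sigma)$ is the orbifold Euler characteristic, and $r_z$ is the order of the stabilizer of the orbit $z$ in $N$. The integer $c_z\geq0$ is twice the delta invariant of a branch representing $z$ in a chart, plus its intersection numbers with the other branches through the same point. All $c_z$ vanish exactly when $N\to Y$ is an embedding.

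**Proposition 2.2.** *There are curves $R_1,R_2$ with $R_i^2\le0$ and $A\cdot R_1>0>A\cdot R_2$.*

*Proof.* Let $\pi:\widetilde X\to X$ resolve the singular points of the underlying space. It inherits an almost complex structure, which is compatible with a symplectic form (compare [8]). Indeed, near the preimage of the singular set, $d\alpha$ defines a positive current with continuous local potentials. Adding a small multiple of the curvature form of a $\pi$-ample exceptional divisor makes it strictly positive. Richberg's theorem [25] then smooths it without changing it farther out.

The exceptional curves form negative definite chains of spheres. So $b_1(\widetilde X)=0$, and $b^+(\widetilde X)=1$ by (3). By the ramification formula, the canonical class $K$ of $\widetilde X$ satisfies
$$K\cdot\pi^*B=-\Big(we+\sum_j(m_j-1)C_j\Big)\cdot B. \tag{5}$$

We use the following consequence of the wall-crossing formula [20] and Taubes' theorem [26]. *On a closed symplectic four-manifold with $b_1=0$, $b^+=1$ and a compatible almost complex structure, let $B$ be an integral class with $B^2-K\cdot B\ge0$. Then $B$ or $K-B$ is a nonnegative combination of classes of holomorphic curves.*

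Put $D=\sqrt{w/e^2}\,e-A$, so that $D^2=0$ and $D\cdot e>0$. Suppose that $D\cdot R>0$ for every curve $R$. The classes $B$ with $\pi^*B$ integral form a lattice in $H^2(X;\mathbb R)$. It contains a sequence
$$B_\nu=t_\nu D+o(1),\qquad t_\nu\to\infty,\qquad D\cdot B_\nu\le0 .$$
This is clear if the line $\mathbb RD$ is rational, and follows from Kronecker's theorem otherwise.

We have $B_\nu^2=o(t_\nu)$, while (5) gives $-K\cdot\pi^*B_\nu\geq t_\nu w\,e\cdot D-o(1)$. So the quoted result applies to $\pi^*B_\nu$ for large $\nu$. The class $\pi^*e$ is nonnegative on all holomorphic curves and negative on $K-\pi^*B_\nu$. Hence $B_\nu$ is a nonzero nonnegative combination of curves in $X$. This contradicts $D\cdot B_\nu\le0$.

Thus some curve $R_1$ has $D\cdot R_1\le0$. Then $A\cdot R_1>0$, and $R_1^2\le0$ by (3). Replacing $A$ by $-A$ gives $R_2$. ∎

### 2.3 The lifts of these curves

We say that a flow on $S^3\subset\mathbb C^2$ has *weights* $(p,q)$ if it is $\operatorname{diag}(e^{2\pi ipt},e^{2\pi iqt})$.

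**Proposition 2.3.** *Let $R$ be a curve with $R^2\le0$. Then $N$ is an embedded three-sphere with weights $(m,q)$, where $q\in\{\beta_1,\beta_2\}$. Its orbits of period $1/m$ lie in $P_0$, and*
$$e\cdot R=\frac1{mq},\qquad R^2=-\frac n{mq},\qquad n=m+q-w. \tag{6}$$

*Proof.* By (4) we have $\chi(\Sigma)>0$. The Euler number $\epsilon=e\cdot R$ is positive as well. By the classification of Seifert manifolds, $N=S^3/\Gamma$ with $\Gamma$ finite, and the lifted flow has weights $p\ge q>0$. Moreover $\epsilon=1/(|\Gamma|pq)$ and $\chi(\Sigma)=(p+q)\epsilon$.

Write $R^2=-n\epsilon$ and $\sum c_z/r_z=c\epsilon$, with $n,c\ge0$. Then (4) reads
$$w=p+q-n-c. \tag{7}$$
The preimage in $S^3$ of the orbit $z$ has total period $|\Gamma|/r_z\ge1/p$. So either $c=0$ or $c\ge q$.

Consider an orbit of period $1/p$ in $S^3$ and its image in $Y$. If $c>0$, then $w/p\le1$, and (2) gives $a\le2$. If $c=0$, the tangent line of $R$ is an eigenline. We may then take $\theta_1=1+q/p$ and $\theta_2=-n/p$, and again $a\le2$. In both cases Proposition 1.2 shows that the image is a simple orbit in $P_0$. Hence $p=m$, and no nontrivial element of $\Gamma$ preserves the orbit.

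Every element of $\Gamma$, however, preserves some orbit of period $1/p$. For $p>q$ there is only one such orbit. For $p=q$, the element acts on the orbit space $S^2$ preserving orientation, so it has a fixed point there. Thus $\Gamma$ is trivial and $q$ is an integer.

It remains to show that $c=0$. Suppose first that $c\ge m$. Then $w\le q$, so by (2) the orbit of period $1/q$ also lies in $P_0$, and $q=m$. If $m>1$, then $R$ is one of the embedded curves $C_j$, so $c=0$. If $m=1$, then $w\le1$. Both are contradictions.

Suppose next that $0<c<m$. Then $c_z>0$ forces $r_z>q$, so $z$ is the unique orbit $\gamma$ of period $1/m$ in $N$. Since $\gamma$ is simple in $Y$, the curve in the chart at $\gamma$ is a single singular branch, and $c=c_zq$. Also $m>1$, so $J$ is integrable there. The return map acts on a suitable parameter $t$ of the branch by $e^{2\pi iq/m}$.

Take holomorphic eigencoordinates $z_1,z_2$ whose orders in $t$ are $i\le j$. If $j=si$, then $z_2$ and $z_1^s$ have the same weight, and we subtract a multiple of $z_1^s$ from $z_2$ to raise $j$. Since the branch is singular, this process ends with $2\le i<j$ and $i\nmid j$. The standard formula for the delta invariant of a branch gives $c_z\ge(i-1)(j-1)$. After renumbering, $\beta_1\equiv iq$ and $\beta_2\equiv jq$ modulo $m$.

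Now $iq\le c<m$, so $\beta_1=iq$ and $w>2q$. By (7), $m\ge w-q+c>q+c\ge jq$, so $\beta_2=jq$. Using (7) once more,
$$m\ge\big(i+j-1+(i-1)(j-1)\big)q=ijq\ge2\beta_2>2\beta_1 .$$
Thus $a(\gamma^2)=2$, contradicting Proposition 1.2.

Hence $c=0$, and (6) follows. The number $e^{2\pi iq/m}$ is an eigenvalue on $P_0$ and $0<q\le m$, so $q\in\{\beta_1,\beta_2\}$. ∎

### 2.4 The intersection of the two curves

Let $N_i,q_i,n_i$ be the data of the curves $R_i$ from Proposition 2.2. Put $\rho_i=|A\cdot R_i|$. This is the absolute value of the intersection number of $N_i$ with $S_x$, so it is a positive integer.

A disc in $N_i$ bounded by an orbit of period $1/m$ defines the class $q_iR_i$, by integration of basic forms. Join two such discs by a cylinder of orbits in $P_0$, on which basic two-forms vanish. This gives a class in $H_2(Y;\mathbb Z)$, so
$$q_2R_2-q_1R_1=\kappa A\qquad\text{with }\kappa\in\mathbb Z. \tag{8}$$
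Pairing with $A$, $R_1$ and $R_2$ gives
$$\kappa w=\rho_1q_1+\rho_2q_2,\qquad \kappa\rho_1=q_2\,R_1\!\cdot\!R_2+\frac{n_1}m,\qquad \kappa\rho_2=q_1\,R_1\!\cdot\!R_2+\frac{n_2}m. \tag{9}$$
In particular $\kappa>0$.

**Lemma 2.4.** *If $P_0$ is a single orbit $\gamma$, then $\kappa=\rho_1=\rho_2=1$.*

*Proof.* Here $\beta_1,\beta_2<m$. So $\gamma$ is nondegenerate with Conley–Zehnder index $2$, and $0<q_i,n_i<m$.

We count finite energy curves of genus zero, in symplectizations and exact cobordisms, whose only positive puncture is at such an orbit. They are somewhere injective, because the orbit is simple. For generic almost complex structures, those with negative ends in families $P_1,\dots,P_s$ therefore form a manifold of dimension
$$2-\sum_j\mu(P_j), \tag{10}$$
see [3, 30]. We also use the compactness theorem [4], and gluing of regular curves along a simple nondegenerate orbit, with coherent orientations [5].

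*Step 1: a Laurent polynomial.* Let $J'$ be a generic cylindrical almost complex structure on $\mathbb R\times Y$. Nontrivial curves come in families of dimension at least one. By (10) and Proposition 1.2 they have no negative ends. Hence planes asymptotic to $\gamma$ cannot break, and modulo translation they form a closed oriented one-manifold.

Their relative homology classes form a torsor over $H_2(Y;\mathbb Z)=\mathbb Z$, which we identify with $\mathbb Z$. Fix a generic $x\in S^3$. Let $k_j$ be the signed number of planes in class $j$, modulo translation, with a marked point mapped to $\mathbb R\times S_x$. Put
$$I_\alpha(T)=\sum_jk_jT^j\in\mathbb Z[T,T^{-1}].$$

*Step 2: for $J'$ close to the cylindrical lift of $J$, the extreme coefficients of $I_\alpha$ are $\pm\rho_1$ and $\pm\rho_2$, and their degrees differ by $\kappa$.*

A plane $u$ defines a class $[u]\in H^2(X;\mathbb R)$ with $e\cdot[u]=1/m$. Changing its relative class by $j$ changes $[u]$ by $jA$. Every curve in $X$ other than $R_1,R_2$ meets both nonnegatively. Since $R_i^2<0$, its class lies in the interior of the cone spanned by $R_1$ and $R_2$.

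As $J'\to J$, planes subconverge to $J$-holomorphic buildings, whose components project to curves or points of $X$. So for $J'$ near $J$, every class $[u]$ lies on the segment from $q_1R_1$ to $q_2R_2$. If $[u]=q_iR_i$, the nontrivial components of the limit lie in $\mathbb R\times N_i$. As $\gamma$ is the shortest orbit of $N_i$, the limit is a single plane.

The complex surface $\mathbb R\times N_i$ is $\mathbb C^2\setminus\{0\}$ with weights $(m,q_i)$. A plane in it asymptotic to $\gamma$ has polynomial components of degrees $1$ and at most $q_i/m<1$. So these planes are $\zeta\mapsto(\zeta,v)$ with $v\in\mathbb C^*$. Modulo translation they sweep out $N_i\setminus\gamma$ exactly once.

These planes are regular. The normal operator is triangular, with two diagonal blocks on line bundles. The block tangent to $\mathbb R\times N_i$ has index $2$. The normal bundle of $N_i$ has rotation number $-n_i/m\in(-1,0)$ along $\gamma$, so its block has index $0$. A Cauchy–Riemann operator of nonnegative index on a line bundle over the plane, with an odd puncture, is surjective [29].

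The two families therefore persist for $J'$ near $J$, and they contribute $\pm\rho_1$ and $\pm\rho_2$. By (8) their degrees differ by $\kappa$.

*Step 3: comparison with a Katok flow.* Apply Step 2 to $Y(4,1,3,2)$, with the complex structure of its quotient and the spheres $N_1^0,N_2^0$. There $m=4$, $(q_1,q_2)=(3,2)$, $(n_1,n_2)=(2,1)$ and $R_1\cdot R_2=1/4$. By (9), $\kappa=\rho_1=\rho_2=1$. So its polynomial is $\pm T^j\pm T^{j+1}$ for some $j$.

Let $\alpha_+>\alpha$ be a large multiple of this Katok form on $Y$, and let $\gamma_+$ be its orbit of index $2$. Give the symplectization a generic almost complex structure that agrees with the chosen cylindrical ones for $\alpha_+$ at the top and for $\alpha$ at the bottom. Planes asymptotic to $\gamma_+$ with a marked point on $\mathbb R\times S_x$ form an oriented one-manifold. By (10) and Step 1, its ends are of two kinds.

- The plane escapes into the upper symplectization. These ends are counted by $I_{\alpha_+}$.
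- The plane breaks into a rigid cylinder from $\gamma_+$ to $\gamma$ and a plane in the lower symplectization. The marked point lies on the plane, since the rigid cylinders miss $\mathbb R\times S_x$ for generic $x$.

By the same dimension count, the rigid cylinders are finite in number. Counting them by homology class gives $\Theta\in\mathbb Z[T,T^{-1}]$ with $I_{\alpha_+}=\pm\Theta\,I_\alpha$. Thus $I_\alpha$ divides $1\pm T$ in $\mathbb Z[T,T^{-1}]$, and Step 2 gives the lemma. ∎

**Proposition 2.5.** *We have $q_1+q_2=w$. The spheres $N_1$ and $N_2$ meet transversally in a single orbit, of period $1/m$.*

*Proof.* We distinguish cases according to the dimension of $P_0$.

Suppose that $\dim P_0=1$. Lemma 2.4 and (9) give $w=q_1+q_2$ and $q_2\,R_1\cdot R_2=1-n_1/m=q_2/m$. Hence $R_1\cdot R_2=1/m$. Both spheres contain $\gamma$, which already contributes at least $1/m$. So $\gamma$ is their only intersection, and it is transverse.

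Suppose that $\dim P_0=3$. Then $\{\beta_1,\beta_2\}=\{m,\beta\}$ with $\beta<m$, and $w=m+\beta$. The curve $C=P_0/S^1$ has genus zero and constant isotropy $m$, so $\chi(C)=2/m$. If $q_i=m$, then $R_i=C$. If $q_i=\beta$, then $R_i^2=0$, and $N_i$ meets $P_0$ only in its shortest orbit. This intersection is transverse, because the eigenvalues on the two tangent lines differ. Thus $R_i\cdot C=1/m$.

As $R_1\ne R_2$, we only have to exclude $q_1=q_2=\beta$. In that case, pairing with the basis $R_1,R_2$ gives $C=\beta e$. Formula (4) for $C$ then gives $e^2=2/(m^2\beta)$. On the other hand, $R_i^2=0$ and $e\cdot R_i=1/(m\beta)$ give $e^2=2/(m^2\beta^2R_1\cdot R_2)$. Hence $R_1\cdot R_2=1/\beta$. By (9) we obtain $\kappa=\rho_1=\rho_2=1$ and $w=2\beta$, which contradicts $w=m+\beta$.

Suppose that $P_0=Y$. Then the action is free, $m=q_i=1$, $w=2$ and $R_i^2=0$. The manifold $X$ has Euler characteristic $4$ and signature $0$, so $4e^2=c_1^2=8$. As before $e^2=2/(R_1\cdot R_2)$, and therefore $R_1\cdot R_2=1$. ∎

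## 3. Proof of the main theorem

We need an equivariant version of the Gromov–McDuff theorem. The proof follows Gromov's argument [15], keeping track of the group.

**Lemma 3.1.** *Let $G$ be a finite group acting diagonally on $\mathbb C^2$, and let $U$ be a bounded, convex, invariant open neighbourhood of $0$. Let $F$ be an exact symplectic four-manifold with a symplectic $G$-action. Suppose that $\Phi$ is an equivariant symplectomorphism between complements of compact sets in $F$ and $U$ that identifies their ends. Then some equivariant symplectomorphism $F\to U$ agrees with $\Phi$ outside a compact set.*

*Proof.* We may assume that the image of $\Phi$ is $U\setminus L$, where $L$ is a rescaled copy of $\overline U$. Glue $\mathbb C^2\setminus L$ to $F$ along $\Phi$. The result $\widehat F$ is exact, connected and standard at infinity. By [22, Theorem 9.4.2] it is symplectomorphic to $\mathbb C^2$ by a map that is the identity near infinity, although possibly not equivariant.

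Compactify the part of $\widehat F$ inside a large bidisc with equal radii. We obtain a closed $G$-manifold $(Q,\omega)$ symplectomorphic to $(S^2\times S^2,\omega_0=\sigma_1+\sigma_2)$, where both factors have the same area. It contains the invariant spheres $S_1=S^2\times\infty$ and $S_2=\infty\times S^2$.

Choose an invariant compatible almost complex structure that is the product structure near $S_1\cup S_2$. The holomorphic spheres in the classes $[S_1]$ and $[S_2]$ form two transverse foliations [15; 22, Section 9.4]. Projecting along their leaves gives an equivariant diffeomorphism $f:Q\to S_1\times S_2$, and $f^*\omega_0$ tames the almost complex structure.

Near $S_1$ we have $f(z_1,z_2)=(g(z_1,z_2),z_2)$, where $z_2$ is a coordinate centred at $\infty$. Here $g(z_1,0)=z_1$, and $g=z_1$ near $S_2$. Replace $g$ by $\tilde g(z_1,z_2)=g(z_1,h(|z_2|)z_2)$, where $h$ is nondecreasing, vanishes near $0$, and equals $1$ outside a small interval. Then $\tilde g^*\sigma_1\wedge\sigma_2>0$ and $\sigma_1\wedge\tilde g^*\sigma_1\ge0$. Make the same change near $S_2$.

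The new map $f$ is an equivariant diffeomorphism equal to the identity near $S_1\cup S_2$, and the segment from $\omega$ to $f^*\omega_0$ consists of symplectic forms. Since $H^2_c(\mathbb R^4)=0$, their difference has an invariant primitive supported away from $S_1\cup S_2$. Moser's theorem gives an equivariant symplectomorphism $\Psi:\widehat F\to\mathbb C^2$ that is the identity near infinity.

The embeddings $z\mapsto s^{-1}\Psi(sz)$ of $\mathbb C^2\setminus L$, for $s\ge1$, join $\Psi$ to the inclusion. As $\mathbb C^2\setminus L$ is simply connected, this isotopy is generated by invariant Hamiltonians that vanish near infinity. Cut them off near the inner boundary and compose $\Psi$ with the resulting ambient isotopy. The new map is the identity outside a compact subset of $F$, so it maps $F$ onto $U$. ∎

**Proof of Theorems A and B.** Put $k=q_1+q_2-m$. By Proposition 2.5 and (6), $(R_1+R_2)\cdot R_i=k\,e\cdot R_i$ for $i=1,2$. Hence
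$$R_1+R_2=ke, \tag{11}$$
and pairing with $e$ shows that $k>0$. Let $Y_0=Y(m,k,q_1,q_2)$. Its spheres $N_i^0$ have the same weights as the $N_i$. Equivariant line bundles over these spheres are classified by their weight, so by (6) the normal bundles agree too. We identify $Y$ with $Y_0$ in three steps.

**Claim 1.** *After an equivariant isotopy of $N_1$ and $N_2$, there is an equivariant diffeomorphism $\Phi$ between neighbourhoods of $N_1\cup N_2$ and $N_1^0\cup N_2^0$ with $\Phi(N_i)=N_i^0$ and $\Phi^*\lambda=\alpha$.*

Let $\gamma=N_1\cap N_2$. Take an equivariant Darboux chart $(z_1,z_2)$ at $\gamma$ that is unitary at the origin, with $R_1$ tangent to the $z_1$-axis. The return map has weights $(q_1,q_2)$. The two curves are graphs $z_2=O(|z_1|^2)$ and $z_1=bz_2+O(|z_2|^2)$ with $b\in\mathbb C$.

As in [13], multiply both graphing functions by a radial cutoff $h$ that vanishes near $0$, equals $1$ for $r\ge\delta$, and satisfies $|rh'|\le\delta$. Their $\bar\partial$-derivatives are then $O(\delta)$. For small $\delta$ the new graphs are invariant and symplectic, meet only at the origin, and coincide with the axes near it. By Section 1.1 and Moser's argument, this defines $\Phi$ near $\gamma$.

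By uniqueness of equivariant tubular neighbourhoods, $\Phi$ extends to orientation-preserving equivariant diffeomorphisms $N_i\to N_i^0$. In dimension three, contact forms with the same Reeb field and orientation form a convex set. So Moser's argument makes these maps preserve the contact forms, without changing them near $\gamma$.

Choose equivariant isomorphisms of the symplectic normal bundles. Near $\gamma$ they differ from $d\Phi$ by invariant gauge transformations over a disc. These are homotopic to the identity, so we may assume that the isomorphisms equal $d\Phi$ there.

Now use the exponential maps of invariant metrics that correspond under $\Phi$ near $\gamma$. They extend $\Phi$ to a neighbourhood of $N_1\cup N_2$. The forms $\Phi^*\lambda$ and $\alpha$ agree at the points of $N_1\cup N_2$, and so do their differentials. Moser's argument proves the claim.

**Claim 2.** *There is a function $s:Y\to\mathbb C$ with $s\circ\varphi_t=e^{2\pi ikt}s$ that vanishes exactly on $N_1\cup N_2$ and equals $y_2\circ\Phi$ near this set.*

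Let $E_k$ be the equivariant line bundle whose invariant sections are the functions of weight $k$. Glue $E_k$, near $N_1\cup N_2$, to the trivial bundle on the complement of $N_1\cup N_2$ by means of $y_2\circ\Phi$. The resulting bundle $E$ has an invariant section with zero set $N_1\cup N_2$, so its Chern class is $R_1+R_2$.

By (11), and because $H^2_{S^1}(Y;\mathbb Z)$ is torsion free, $E$ is isomorphic to $E_k$. Near $N_1\cup N_2$ an isomorphism is a nowhere vanishing invariant function. This function has an invariant logarithm on a smaller neighbourhood, since $R_1\cup R_2$ is homeomorphic to $S^2\vee S^2$. We may therefore arrange that it equals $1$ there. The section of $E$ now gives $s$.

**Claim 3.** *The germ of $\Phi$ extends to an equivariant diffeomorphism $Y\to Y_0$ that pulls $d\lambda$ back to $d\alpha$.*

The hypersurface $F=\{s>0\}$ is transverse to the flow, and
$$Y\setminus(N_1\cup N_2)=S^1\times_{\mathbb Z/k}F .$$
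Thus $(F,d\alpha)$ is an exact symplectic manifold with an action of $\mathbb Z/k$. The map $\Phi$ identifies its end with the end of the convex domain $F_0$ in (1). Lemma 3.1 gives an equivariant symplectomorphism $\Psi:F\to F_0$ that equals $\Phi$ outside a compact set. The map $\varphi_t(x)\mapsto\varphi_t(\Psi(x))$ agrees with $\Phi$ near $N_1\cup N_2$, and it gives the required extension.

The pullback of $\lambda$ under this extension has the same differential and the same Reeb field as $\alpha$. Moser's argument, applied to the segment between the two forms, proves Theorem B. After rescaling, Theorem A follows from Section 1.1. ∎

**Proof of Corollary C.** Rescale so that the least common period is $1$, and put $\ell_j=1/w_j$. At a point of $Y_0$, the set of indices $j$ with $y_j\neq0$ is a single index, a pair $i\le2<j$, or all four indices. This gives the prime lengths. By (11) and (6), the volume is
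$$e^2=\frac1k\Big(\frac1{mq_1}+\frac1{mq_2}\Big)=\frac{m+k}{mkq_1q_2}=(\ell_1+\ell_2)\ell_3\ell_4 .$$

Suppose that the metric is reversible. The map $\iota(v)=-v$ has no fixed points and satisfies $\iota\varphi_t=\varphi_{-t/2}\,\iota\,\varphi_{t/2}$. So $\iota$ and $\varphi_{1/(2m)}$ generate a free action of $(\mathbb Z/2)^2$ on the union of the shortest orbits. Unless all $w_j$ are equal, this union is a circle or a three-sphere, and neither admits such an action. Hence all $w_j$ are equal, which is the round case. ∎
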